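\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\rank}{rank}
\newcommand\A{\mathcal A}
\newcommand\Sp{\mathcal S}
\newcommand\U{\mathcal U}
\newcommand\FF{\mathcal{FF}}
\newcommand\Z{\mathbf Z}
\newcommand\bdy{\partial}

\title{The splitting complexes of a free group:\\ Hyperbolicity and the rank of edge groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $F_n$ be a free group of finite rank $n\ge 2$. In this paper a \emph{splitting} of $F_n$ is a minimal action on a simplicial tree, without inversions, having exactly one orbit of edges and having finitely generated edge stabilizers. Splittings are considered up to equivariant isomorphism. The stabilizer of an edge is the \emph{edge group}, its rank is the \emph{rank} of the splitting, and a splitting of rank~$0$ is \emph{free}. Two splittings are \emph{compatible} if they are equal, or if they are obtained from a minimal $F_n$-tree with two orbits of edges by collapsing one orbit or the other.

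A \emph{family} is a collection $\A$ of finitely generated subgroups of $F_n$ which contains the trivial subgroup and is closed under conjugation and under passage to free factors. It has \emph{rank $\le k$} if all of its members do. The \emph{splitting graph} $\Sp(F_n;\A)$ has a vertex for each splitting with edge group in $\A$, and an edge for each pair of distinct compatible splittings. We write $\Sp_k(F_n)$ when $\A$ consists of all subgroups of rank~$\le k$, and $\Sp_\infty(F_n)$ when it consists of all finitely generated subgroups. The group $\Out(F_n)$ acts on each of the graphs
$$\Sp_0(F_n)\subset\Sp_1(F_n)\subset\Sp_2(F_n)\subset\cdots\subset\Sp_\infty(F_n).$$
The first is the $1$-skeleton of the free splitting complex, which Handel and Mosher proved to be Gromov hyperbolic \cite{HM}. The second is a model for the cyclic splitting complex, which Mann proved to be hyperbolic \cite{Mann}.

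We measure hyperbolicity as in \cite{HPW}. A connected graph is \emph{$\delta$-hyperbolic} if for every geodesic triangle there is a vertex within distance $\delta$ of all three sides. Our main result extends hyperbolicity to edge groups of every rank, with a constant which does not depend on $n$ and which is asymptotically optimal.

\begin{maintheorem}
There is a universal constant $\kappa$ such that the following hold for every $n\ge2$.
\begin{enumerate}
\item For every $k\ge0$ and every family $\A$ of rank $\le k$, the graph $\Sp(F_n;\A)$ is connected and $\delta$-hyperbolic, with
$$\delta=k+\kappa\log(k+2).$$
\item For every $k\ge3$ there is a family $\A$ of rank $\le k$ such that $\Sp(F_n;\A)$ is not $\delta$-hyperbolic for any $\delta<k-3$.
\item For $k\ge3$ the graph $\Sp_k(F_n)$ is not $\delta$-hyperbolic for any $\delta<(k-2)/4$. The graph $\Sp_\infty(F_n)$ is connected and contains a quasi-isometrically embedded Euclidean quadrant, so it is not hyperbolic.
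\end{enumerate}
\end{maintheorem}

Thus the best hyperbolicity constant of $\Sp_k(F_n)$ is comparable to $k$ for $k\ge3$, uniformly in $n$, and the bound on rank in~(1) cannot be dropped. All of the graphs in~(1) have infinite diameter, and fully irreducible outer automorphisms act loxodromically on every $\Sp_k(F_n)$; see Proposition~\ref{PropFF}. We have not decided whether the logarithmic term in~(1) is needed, nor have we found the exact coefficient of $k$ for the particular graphs $\Sp_k(F_n)$.

Other proofs of the Handel--Mosher theorem are due to Hilion and Horbez \cite{HH} and to Bestvina and Feighn \cite{BFsub}. Versions for free products, and for maximal cyclic edge groups, are in \cite{HMrel} and \cite{Horbez}. In all of these works the edge groups are trivial or cyclic, and the constants are allowed to depend on the complexity of the ambient group. Curve graphs are known to be uniformly hyperbolic \cite{Aougab,Bowditch,CRS,HPW}, and the corresponding question for $\Sp_0(F_n)$ is posed by Clay, Qing and Rafi in \cite{CQR}. Our proof of~(1) does not use the hyperbolicity of any of these graphs.

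Item~(3) may be compared with the quasiflats found by Sabalka and Savchuk in the edge splitting graph \cite{SabSav}, and with those in Kakimizu complexes of surfaces \cite{Schultens}. Ours arise from the growth of edge groups.

\subsection*{Outline of the proof}

\subparagraph{Section~\ref{SecHalf}.} We encode a splitting as an invariant collection of nested subsets of $\bdy F_n$, called half-spaces. This material is essentially standard.

\subparagraph{Sections~\ref{SecCorners} and~\ref{SecShorten}.} We treat the case $k=0$. Two free splittings are joined by the set of their embedded \emph{corners}, an algebraic form of Hatcher's sphere surgery \cite{Hatcher} modelled on the unicorn arcs of Hensel, Przytycki and Webb \cite{HPW}. The scheme of combing a path and then shortening it is that of \cite{HM} and \cite{HH}. There the shortening takes a time which depends on $n$. Lemma~\ref{LemKey} achieves it in two bounded steps.

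\subparagraph{Section~\ref{SecSurgery}.} We define a surgery which moves an arbitrary splitting toward a fixed free splitting and lowers its rank. It is related to the unfolding lemmas of \cite{BFouter,DiaoFeighn}, and we organize it like the dismantling projections of Hensel, Osajda and Przytycki \cite{HOP}.

\subparagraph{Section~\ref{SecUpper}.} We prove item~(1). As in the method of Kapovich and Rafi \cite{KR}, which Mann also used, geodesics of $\Sp_0$ serve as guesses for geodesics in the larger graph. We estimate the error directly in order to obtain the coefficient~$1$ in front of $k$.

\subparagraph{Section~\ref{SecLower}.} We prove items~(2) and~(3), using towers of subgroups whose ellipticity can be lost only one level at a time along a path.

\section{Splittings and half-spaces}
\label{SecHalf}

From now on we write $F=F_n$ and omit it from the notation. Let $\Gamma$ be a Cayley tree of $F$, with space of ends $\bdy F$. Each $g\ne1$ has an attracting and a repelling fixed point $g^+,g^-\in\bdy F$. If $H<F$ is finitely generated of infinite index then its limit set $\bdy H$ is nowhere dense, and it contains $g^+$ if and only if $H$ contains a nontrivial power of $g$. Let $\Omega$ be the complement of the union of all these limit sets. It is invariant, and it is dense by Baire's theorem.

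\subsection{Half-spaces, walls and corners}

\begin{definition}
A \emph{half-space} is a nonempty proper subset $A\subset\Omega$ whose stabilizer $H$ is finitely generated of infinite index, and whose characteristic function extends to a locally constant function $\chi_A$ on $\bdy F-\bdy H$. We write $A^*=\Omega-A$. The pair $\{A,A^*\}$ is a \emph{wall}, and $A^\pm$ stands for either of its \emph{sides}.
\end{definition}

The half-spaces with trivial stabilizer are exactly the traces on $\Omega$ of the nonempty proper clopen subsets of $\bdy F$. We call them \emph{clopen half-spaces} and identify them with those subsets. No nontrivial element of $F$ preserves the wall of a clopen half-space.

Half-spaces $X,Y$, or their walls, \emph{cross} if all four \emph{corners} $X^\pm\cap Y^\pm$ are nonempty. Otherwise they are \emph{nested}. We write $X\prec Y$, and say that the wall of $X$ is \emph{inside} $Y$, if one of $X,X^*$ is a proper subset of $Y$. Suppose that $X$ and $Y$ cross. Then:
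\begin{description}
\item[(N1)] A half-space nested with both $X$ and $Y$ is nested with all four corners, because one of its sides is contained in a corner.
\item[(N2)] A half-space nested with one of $X,Y$ crosses at most one of $X\cap Y$, $X\cup Y$.
\end{description}

A \emph{support} of a half-space $A$ with stabilizer $H$ is an $H$-invariant, $H$-cocompact subtree $\Gamma_A\subset\Gamma$ such that $\chi_A$ is constant on the boundary of each component of $\Gamma-\Gamma_A$. To find one, start with any $H$-cocompact invariant subtree and enlarge it by a bounded amount. We put $\Gamma_{gA}=g\Gamma_A$.

\begin{lemma}\label{LemFinite}
Only finitely many translates of a half-space $A$ cross a given clopen half-space, and only finitely many lie between two given half-spaces $A_1\subset A_2$.
\end{lemma}

\begin{proof}
Only finitely many translates of $A$ have support meeting a given finite subtree. Half-spaces with disjoint supports are nested, which proves the first claim. For the second, choose edges of $\Gamma$ cutting off subsets of $A_1$ and of $A_2^*$. If $\Gamma_{gA}$ misses the finite subtree spanned by these two edges, then the boundary of a single component of $\Gamma-\Gamma_{gA}$ meets both subsets, and so $gA$ does not lie between $A_1$ and $A_2$.
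\end{proof}

\subsection{The half-spaces of a splitting}

Let $T$ be a minimal $F$-tree with finitely generated edge stabilizers, $o\in T$ a vertex, and $e$ an oriented edge. Let $A(e)$ be the set of $\xi\in\Omega$ such that $go$ lies in front of $e$ for all $g\in F$ close to $\xi$. The following is a form of the compatibility criterion of Scott--Swarup \cite{ScottSwarup} and Guirardel \cite{Guirardel}.

\begin{lemma}\label{LemDictionary}
Each $A(e)$ is a half-space with the same stabilizer as $e$. This construction identifies splittings with orbits of walls that are nested with all of their translates. Two splittings are compatible if and only if their half-spaces are pairwise nested. An element $g\ne1$ is hyperbolic in a splitting if and only if for one of its half-spaces $A$ the values $\chi_A(g^+)$, $\chi_A(g^-)$ are defined and different.
\end{lemma}

\begin{proof}
Let $H$ be the stabilizer of $e$, which has infinite index by minimality. Under an equivariant map $\Gamma\to T$, the preimage of the midpoint of $e$ consists of finitely many $H$-orbits of points. So the side of $e$ containing $go$ defines a locally constant function on $\bdy F-\bdy H$, independent of $o$. This function takes different values at $g^\pm$ if the axis of $g$ contains $e$, and it never does so if $g$ is elliptic. Since $e$ lies on some axis, both $A(e)$ and its complement $A(\bar e)$ are nonempty.

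The sets $A(e)$ are pairwise nested. Two distinct oriented edges give the same set only if they are coherently oriented along a segment whose interior vertices have valence~$2$. If this happened for $e$ and $ge$ then $T$ would be a line. That is impossible, since $F$ has no nontrivial finitely generated normal subgroup of infinite index. So the stabilizer of $A(e)$ is $H$.

Conversely, consider the sides of one or two orbits of pairwise nested walls. Dunwoody's theorem \cite[Theorem~2.1]{Dunwoody} says that a nested collection of sets, closed under complement and having finite intervals, is the set of oriented edges of a tree, ordered by inclusion of half-trees. By Lemma~\ref{LemFinite} we obtain an $F$-tree, and we subdivide any inverted edges. For each of the half-spaces $A$, north--south dynamics gives elements $g$ with $gA\subsetneq A$ whose attracting points are dense in $A$. Hence the tree is minimal, and the edge labelled $A$ has half-space $A$. For one orbit this inverts the first construction. For two orbits it exhibits the two splittings as compatible. Finally, collapsing edges does not change the half-spaces of the remaining edges, so compatible splittings have nested half-spaces.
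\end{proof}

Free splittings are denoted by lower case letters. If a clopen half-space $X$ is nested with its translates then $[X]$ denotes its free splitting. The next lemma is proved by the corner counting argument of Dunwoody and Kr\"on; see \cite{Kron}.

\begin{lemma}\label{LemEmbed}
If some clopen half-space is nested with all half-spaces of the free splittings $t$ and $z$, then some free splitting is compatible with both $t$ and $z$.
\end{lemma}

\begin{proof}
Let $\mathcal W$ be the set of all such half-spaces. Let $|W|$ be the number of edges of $\Gamma$ whose walls cross $W$. These edges form a finite subtree, and there are only finitely many orbits of $W$ with a given value of $|W|$. If $W,W'\in\mathcal W$ cross then by (N1) and (N2) the sets $W\cap W'$ and $W\cup W'$ lie in $\mathcal W$, and
$$|W\cap W'|+|W\cup W'|\le|W|+|W'|.$$
So the set $\mathcal W_0$ of minimizers is closed under these two operations on crossing pairs. Let $\mu(W)<\infty$ be the number of elements of $\mathcal W_0$ crossing $W$. For crossing $W,W'\in\mathcal W_0$ the same inequality holds for $\mu$, and it is strict because $W$ crosses $W'$ but crosses neither $W\cap W'$ nor $W\cup W'$. A minimizer of $\mu$ on $\mathcal W_0$ is therefore nested with its translates.
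\end{proof}

\section{Corners of free splittings}
\label{SecCorners}

In Sections~\ref{SecCorners} and~\ref{SecShorten} all half-spaces are clopen, unless a general splitting is mentioned. The metric of $\Sp_0$ is $d$, and $N_r$ denotes the $r$-neighborhood of a set of vertices. A \emph{path} is a sequence of splittings in which consecutive terms are compatible.

\begin{definition}
For free splittings $a,b$, the set $\U(a,b)=\U(b,a)$ consists of $a$, $b$, and all $[A\cap B]$, where $A$, $B$ are crossing half-spaces of $a$, $b$ respectively and $A\cap B$ is nested with its translates.
\end{definition}

Two observations about a corner $X=A\cap B$ of such a crossing pair will be used repeatedly. Both follow by inspecting corners.
\begin{description}
\item[(C1)] Every wall of $b$ that crosses $X$ is inside $B$ and crosses $A$. If $B'\subsetneq B$ is a half-space of $b$ then $X\cap B'=A\cap B'$ and $X^*\cap B'=A^*\cap B'$. If this $B'$ crosses $A$, then either it crosses $X$ or $X=A\cap B'$.
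\item[(C2)] If $E$ is nested with $A$, and no side of $E$ that is a proper subset of $A$ crosses $B$, then $E$ is nested with $X$.
\end{description}

\begin{lemma}\label{LemCross}
Suppose that $A$ crosses $B$ and $C$ crosses $D$, that $A,C$ are nested, and that $B,D$ are nested. If $X=A\cap B$ crosses $Y=C\cap D$ then one of the following holds:
\begin{enumerate}
\item[(i)] $A$ crosses $D$, \ $A\prec C$, and $D\prec B$;
\item[(ii)] $B$ crosses $C$, \ $B\prec D$, and $C\prec A$;
\item[(iii)] $A=C$ and $D^*\subsetneq B$;
\item[(iv)] $B=D$ and $C^*\subsetneq A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $X$ meets $Y$ we have $A\subset C$ or $C\subset A$ or $C^*\subsetneq A$, and similarly for $B,D$. Neither of $X,Y$ contains the other. So $A=C$ gives~(iii) and $B=D$ gives~(iv), and in all other cases we may assume by symmetry that $A\prec C$ and $D\prec B$.

Let $A_0\subsetneq C$ and $D_0\subsetneq B$ be sides of $A$ and $D$. Then $A_0^*\supset C^*$ meets both sides of $D$, and $D_0^*\supset B^*$ meets both sides of $A$. So (i) holds unless $A_0\cap D_0=\emptyset$. In that event, according as $(A_0,D_0)$ is $(A,D)$, $(A,D^*)$ or $(A^*,D)$, we would have $X\cap Y=\emptyset$, $X\subset Y$ or $Y\subset X$. So $(A_0,D_0)=(A^*,D^*)$. Then also $C^*\subsetneq A$ and $B^*\subsetneq D$, and the same argument gives~(ii) unless $C^*\cap B^*=\emptyset$. But then $X^*\cap Y^*=(A^*\cup B^*)\cap(C^*\cup D^*)$ is empty, a contradiction.
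\end{proof}

\subsection{Markings and leaves}

Fix a free splitting $b$, the \emph{target}. The group $F$ acts freely and transitively on its walls. In the language of spheres, a marking selects discs of $b$ along which to perform surgery, and a leaf is an outermost piece of the result.

\begin{definition}
A \emph{marking} is an $F$-invariant set $I$ of pairs $(E,\beta)$, where $E$ is a half-space crossing a wall $\beta$ of $b$, such that $E\cup E'\ne\Omega$ whenever $(E,\beta),(E',\beta)\in I$. It is an \emph{$a$-marking} if every such $E$ is a half-space of $a$. A half-space $X$ is \emph{marked at $\beta$}, or at either side of $\beta$, if $X$ crosses $\beta$ and $X\subset E$ for some $(E,\beta)\in I$. Note that $X$ and $X^*$ are never marked at the same wall. We write $J\le I$ if whatever is marked by $J$ is marked by $I$.

A \emph{leaf} of $a$ for $I$ is a pair $(A,B)$ of half-spaces of $a$ and $b$ such that $A$ is marked at $B$, and neither $A$ nor $A^*$ is marked at any wall inside $B$.
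\end{definition}

The walls at which $A$ or $A^*$ is marked form a finite set of edges in the tree of $b$. So if one of these walls is inside $B$, then there is a leaf $(A^\pm,B')$ with $B'\subsetneq B$. If the set is nonempty then there are two leaves $(A^\pm,B')$, $(A^\pm,B'')$ with $B'\cap B''=\emptyset$, and these lie in different $F$-orbits.

Let $\Lambda_I(a)$ be the set of $[A\cap B]$ for leaves $(A,B)$ of $a$. If no half-space of $a$ is marked, put $\Lambda_I(a)=\{a\}$. The next lemma shows that this makes sense.

\begin{lemma}[Combing]\label{LemComb}
If $(A,B)$, $(C,D)$ are leaves for $I$ and if $A,C$ are nested, then $A\cap B$, $C\cap D$ are nested. Consequently $\Lambda_I(a)\subset\U(a,b)$, and if $a,c$ are compatible then the elements of $\Lambda_I(a)\cup\Lambda_I(c)$ are pairwise compatible.
\end{lemma}

\begin{proof}
We exclude the four cases of Lemma~\ref{LemCross}. In (i) and (iii) a side of $A$ is marked at $D\prec B$. In (ii) a side of $C$ is marked at $B\prec D$. In (iv) both $C$ and $C^*$ are marked at $B$. This proves the first sentence, and the rest follows, using (C2) when one of $a,c$ has no marked half-space.
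\end{proof}

Every element of $\U(a,b)$ other than $a,b$ has the form $[A\cap B]$ for a crossing pair $(A,B)$ which is \emph{tight}, meaning that neither half-space can be replaced by a smaller one of the same splitting without changing the intersection or losing the crossing. This follows from Lemma~\ref{LemFinite}.

\begin{lemma}\label{LemTight}
If $(A,B)$ is tight and $X=A\cap B$ is nested with its translates, then $(A,B)$ is a leaf for the $a$-marking consisting of the orbit of $(A,\{B,B^*\})$.
\end{lemma}

\begin{proof}
Otherwise there is $g\ne1$ such that $gB$ crosses $A$, a side $B_0$ of $gB$ is a proper subset of $B$, and a side $A_0$ of $A$ is a proper subset of $gA$. Tightness of $(A,B)$ and of $(gA,gB)$ gives $X\not\subset B_0$ and $gX\not\subset A_0$. We show that $X$ crosses $gX$.

If $A_0=A$ and $B_0=gB$, then $X\cap gX=A\cap gB\ne\emptyset$, neither set contains the other by tightness, and both miss $B^*$.

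If $A_0=A$ and $B_0=gB^*$, then tightness gives $X\cap gX=X\cap gB\ne\emptyset$ and $gX\not\subset X$. Also $A\cap gB^*\subset X-gX$, and both sets miss $gA^*$. The case $A_0=A^*$, $B_0=gB$ is symmetric to this one.

If $A_0=A^*$ and $B_0=gB^*$, then $A\cap gB^*\subset X-gX$ and $A^*\cap gB\subset gX-X$, and both sets miss $A^*\cap gB^*$. Since $A^*$ is disjoint from $gA^*$, it contains neither of $g^\pm$. So the nested sets $A^*$, $g^2A^*$ do not cover $\bdy F$, and neither contains the other. They are therefore disjoint, and $g^2A^*\subset A\cap gA$. Likewise $g^2B^*\subset B\cap gB$. Hence $X\cap gX$ contains the nonempty set $g^2(A^*\cap B^*)$.
\end{proof}

\begin{lemma}\label{LemPath}
Let $I$ be an $a$-marking and $u\in\Lambda_I(a)$. There is a path from $a$, through $u$, to a splitting compatible with $b$, each term of which lies in $\Lambda_J(a)$ for some $a$-marking $J$. For the terms up to $u$ we may take $J\le I$.
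\end{lemma}

\begin{proof}
Fix a wall $\beta$ of $b$. Up to its effect, an $a$-marking is the same as a set of half-spaces of $a$ crossing $\beta$ which is closed under passing to smaller such half-spaces and contains no complementary pair. We can always delete a maximal element. We can also add a half-space which is minimal among those having neither side marked. So there is a chain of $a$-markings $\emptyset=I_0\le\cdots\le I_r$ passing through $I$, adding one half-space at a time, such that $I_r$ marks one side of each wall of $a$ crossing $\beta$.

By (C2) the elements of $\Lambda_{I_1}(a)$ are compatible with $a$. By (C1) the elements of $\Lambda_{I_r}(a)$ are compatible with $b$. For $i\ge1$ take two leaves $(A^\pm,B')$, $(A^\pm,B'')$ for $I_i$ with $B',B''$ disjoint. Passing to $I_{i+1}$ marks $A^\pm$ at just one new wall, so one of them remains a leaf. Thus $\Lambda_{I_i}(a)$ meets $\Lambda_{I_{i+1}}(a)$, and Lemma~\ref{LemComb} completes the proof.
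\end{proof}

\subsection{Properties of the sets $\U(a,b)$}

The following properties should be compared with the fellow traveling theorems for surgery paths in \cite{CQR}.

\begin{proposition}\label{PropU}
For all free splittings $a,b,c$ and all $x\in\U(a,b)$ the following hold:
\begin{description}
\item[(U1)] A splitting of any rank which is compatible with $a$ and $b$ is compatible with~$x$.
\item[(U2)] $\U(a,b)$ spans a connected subgraph, and $\U(a,b)\subset N_{d(a,c)}\,\U(c,b)$. In particular $\U(a,b)\subset N_{d(a,b)}(b)$.
\item[(U3)] For every marking $I$ the set $\Lambda_I(x)$ meets $\U(a,b)$. Also $\U(x,b)\subset N_1\,\U(a,b)$.
\item[(U4)] $\U(a,b)\subset N_1\bigl(\U(a,x)\cup\U(x,b)\bigr)$.
\item[(U5)] If $u\in\U(a,b)$ and $4\le r\le d(a,u)$, then there is $w\in\U(a,b)$ with $d(w,u)=r$ and $u\in N_1\,\U(w,b)$.
\end{description}
\end{proposition}

\begin{proof}
Item (U1) is (N1). By Lemma~\ref{LemTight}, each element of $\U(a,b)$ other than $b$ lies in $\Lambda_I(a)$ for some $a$-marking $I$. So connectivity follows from Lemma~\ref{LemPath}. The inclusion in (U2) follows from Lemma~\ref{LemComb} when $d(a,c)\le1$, and in general by induction.

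For (U3) we may assume that $x=[X]$ with $X=A\cap B$, and that $X^\pm$ is marked at some wall. By (C1) that wall is inside $B$, so there is a leaf $(X^\pm,B')$ with $B'\subsetneq B$. Its corner is $A^\pm\cap B'$, which gives an element of $\U(a,b)$. The second statement follows from the first and Lemmas~\ref{LemComb} and~\ref{LemTight}.

For (U4), let $u\in\U(a,b)$. We may assume that $x,u\notin\{a,b\}$ and that $x,u$ are not compatible. Choose tight pairs $(A,B)$ for $x$ and $(C,D)$ for $u$ whose corners cross, and apply Lemma~\ref{LemCross}. In cases (i) and (iii), a side of $A$ is marked at $D\prec B$ by the marking $I$ that Lemma~\ref{LemTight} associates to $(C,D)$. So there is a leaf $(A^\pm,B')$ with $B'\subsetneq B$. By tightness and (C1), its corner is also a corner of $A\cap B$ and $B'$. It therefore defines an element of $\U(x,b)$, which is compatible with $u\in\Lambda_I(a)$. Cases (ii) and (iv) are obtained by exchanging the roles of $a$ and $b$.

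For (U5), the case $u=b$ follows from connectivity. Otherwise $u\in\Lambda_I(a)$ for an $a$-marking $I$, and Lemma~\ref{LemPath} gives $J\le I$ and $w\in\Lambda_J(a)$ with $d(w,u)=r$. We may assume that $w=[A\cap B]$ for a $J$-leaf $(A,B)$, since otherwise $w=a$. This is not an $I$-leaf, because $r>1$. So there is an $I$-leaf $(A^\pm,B')$ with $B'\subsetneq B$, defining a splitting $y$ compatible with $u$. If $B'$ crosses $A\cap B$ then $y\in\U(w,b)$ and we are done.

Suppose not. Then $A\cap B=A\cap B'$ by (C1), and since $y\ne w$ the $I$-leaf is $(A^*,B')$. We claim that no wall of $b$ inside $B'$ crosses $A$. By (C1) this makes $w$ and $y$ compatible with $b$, giving the contradiction $r\le3$.

To prove the claim, suppose that $g^{-1}B'\prec B'$ crosses $A$. Then $gA$ crosses $B'$ and neither of its sides is $I$-marked at $B'$. So neither side is contained in $A^*$, and some side $E$ of $gA$ is contained in $A$. The set $E$ meets $B'\subset B$, and it meets $A\cap B'^*\subset B^*$. Since $E^*\supset A^*$, it follows that $E$ crosses $B$ and is $J$-marked at $B$. But $(gA,gB)$ is a $J$-leaf, so $B\not\prec gB$. The wall of $B'$ is inside both $B$ and $gB$, and we conclude that $gB\subset B$. Now $B\supset gB\supset gB'$ and $B'\prec gB'$. In the tree of $b$, the edges of $B$ and $B'$ are therefore farther apart than those of $gB$ and $gB'$, which is absurd.
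\end{proof}

\section{Shortening paths of free splittings}
\label{SecShorten}

For free splittings $a,c$ let $i(a,c)$ be the number of walls of $c$ that cross a given wall of $a$. We keep the target $b$.

\begin{lemma}[Two step shortening]\label{LemKey}
Let $a$ and $c$ be compatible with $t$, and let $I$ be a $t$-marking such that $d(t,z)\ge3$ for some $z\in\Lambda_I(t)$.
\begin{enumerate}
\item For all $x\in\Lambda_I(a)$ and $y\in\Lambda_I(c)$ we have $i(x,y)\le1$.
\item If $i(a,c)\le1$ then each $x\in\Lambda_I(a)$ is compatible with some $y\in\Lambda_I(c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both $a$ and $c$ have leaves, for otherwise one of them would be compatible with $t$ and $z$. Let $(A,B)$, $(C,D)$ be leaves of $a$, $c$ such that $X=A\cap B$ crosses $Y=C\cap D$. By Lemma~\ref{LemComb}, $A$ crosses $C$. We claim that $B=D$.

Suppose not. Since $B$ meets $D$, by symmetry we may assume that $B\subsetneq D$ or $B^*\subsetneq D$. There is a half-space $E\supset A$ of $t$ which is marked at $B$. Since $C$ is nested with $E$ and crosses $A$, some side $C_0$ of $C$ is contained in $E$. It does not cross $B$, for otherwise it would be marked at $B\prec D$. As $C_0^*\supset E^*$ meets both sides of $B$, we have $C_0\subset B$ or $C_0\subset B^*$.

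If $B\subsetneq D$ then $C_0\subset B^*$, because $C_0$ meets $D^*$. So $X\subset B\subset C_0^*\cap D$, and the last set is contained in a side of $Y$. This is a contradiction.

If $B^*\subsetneq D$ then $C_0\subset B$, again because $C_0$ meets $D^*$. This case is symmetric in the two leaves, so also some side $A_0$ of $A$ is contained in $D$. Let $X_0$ be the side of $X$ that agrees with $A_0$ on $B$, and let $Y_0$ be the side of $Y$ that agrees with $C_0$ on $D$. Then $Y_0$ misses $B^*$ and $X_0$ misses $D^*$, so
$$X_0\cap Y_0=A_0\cap C_0.$$
By (N1) the right side is nested with all half-spaces of $t$. By (N1) and Lemma~\ref{LemComb} the left side is nested with all half-spaces of $z$. Lemma~\ref{LemEmbed} gives $d(t,z)\le2$, a contradiction. The claim is proved.

Fix $(A,B)$. At most one translate of a given leaf of $c$ has second entry $B$, which proves~(1). If $i(a,c)\le1$ then at most one leaf of $c$ has a corner crossing $X$: its second entry is $B$, and its first entry is the marked side of the unique wall of $c$ crossing $A$. Since the leaves of $c$ form at least two orbits, (2) follows.
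\end{proof}

\begin{proposition}\label{PropMerge}
If $d(a,c)\le m$, if $u\in\U(a,b)$, and if $d(a,u)>10m+1$, then $u\in N_6\,\U(c,b)$.
\end{proposition}

\begin{proof}
Consider a path $a_0,\ldots,a_\ell$ with $a_0\in\U(a,b)$ and $a_\ell\in\U(c,b)$. If $\ell\ge3$ and $d(a_0,b)\ge5$ we can perform the following move. By Lemma~\ref{LemPath} there are an $a_1$-marking $I$ and $z\in\Lambda_I(a_1)$ with $d(a_1,z)=3$. Replace each $a_j$ by some $a'_j\in\Lambda_I(a_j)$, using (U3) to keep the endpoints in $\U(a,b)$ and $\U(c,b)$. By Lemma~\ref{LemComb} the result is a path, and $d(a_0,a_0')\le 1+3+1=5$.

After one move, the terms with indices $0$ and $2$ have intersection number at most~$1$, by Lemma~\ref{LemKey}(1). In a second move we may choose the term with index $2$ to be compatible with the term with index $0$, by Lemma~\ref{LemKey}(2); this does not conflict with the choice of endpoints, since $2<\ell$. We may then delete the term with index~$1$.

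Start with a geodesic from $a$ to $c$ and repeat until no move is possible. At most $2m$ moves are made. We obtain $x\in\U(a,b)$ with $d(a,x)\le10m$, and $y\in\U(c,b)$ with $d(x,y)\le4$; here $y$ is either the other endpoint of the path or $b$. By (U2) we have $\U(a,x)\subset N_{10m}(a)$. So (U4), (U2) and (U3) give
$$u\in N_1\,\U(x,b)\subset N_5\,\U(y,b)\subset N_6\,\U(c,b). \qedhere$$
\end{proof}

\begin{theorem}\label{ThmZero}
The graph $\Sp_0$ is connected, and there is a constant $h$, independent of $n$, such that:
\begin{enumerate}
\item Every geodesic from $a$ to $b$ lies in $N_h\,\U(a,b)$.
\item Each side of a geodesic triangle lies within distance $h$ of the union of the other two, and some vertex is within distance $h$ of all three sides.
\end{enumerate}
\end{theorem}

\begin{proof}
Connectivity follows from (U2).

\smallskip\textbf{Step 1.} \emph{Each $u\in\U(a,b)$ lies within distance $16\lceil\sqrt L\,\rceil+1$ of any path of length $L$ from $a$ to $b$.} Suppose not, and put $m=\lceil\sqrt L\,\rceil$. Choose $a=c_0,\ldots,c_m=b$ on the path with $d(c_j,c_{j+1})\le m$. If $u_j\in\U(c_j,b)$ satisfies $d(u,u_j)\le6j$ then $d(u_j,c_j)>10m+1$. Proposition~\ref{PropMerge} then gives $u_{j+1}\in\U(c_{j+1},b)$ with $d(u,u_{j+1})\le6(j+1)$. Starting from $u_0=u$ we reach $u_m=b$, so $d(u,b)\le6m$, a contradiction.

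\smallskip\textbf{Step 2.} Call a path \emph{efficient} if the length of each subpath is at most $3$ times the distance between its endpoints. Let $Z$ be an efficient path from $a$ to $b$, and choose $u\in\U(a,b)$ at maximal distance $R$ from $Z$. We bound $R$, assuming as we may that $R\ge4$.

If $d(a,u)<3R$ put $x=a$. Otherwise use (U5) to choose $x\in\U(a,b)$ with $d(x,u)=3R$. In either case there is $u_1\in\U(x,b)$ with $d(u,u_1)\le1$. Repeat this in $\U(b,x)$. We obtain $y\in\U(x,b)$, which either equals $b$ with $d(y,u_1)<3R$ or has $d(y,u_1)=3R$, and we obtain $u_2\in\U(x,y)$ with $d(u_1,u_2)\le1$. By (U3) we have $d(y,Z)\le R+1$.

Join $x$ and $y$ by geodesics to nearest points of $Z$, and join those points along $Z$. The resulting path has length at most $2R+1+3(8R+2)=26R+7$, and it stays at distance at least $R$ from $u$. Step~1, applied to $u_2$, gives
$$R-2\le16\lceil\sqrt{26R+7}\,\rceil+1.$$
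Hence $R\le R_0$ for a universal constant $R_0$.

Conversely, let $z\in Z$. Some two consecutive terms of a path from $a$ to $b$ in $\U(a,b)$ are within $R_0$ of the parts of $Z$ before and after $z$, respectively. By efficiency, $d(z,\U(a,b))\le7R_0+3$. With $h=8R_0+3$ this proves~(1), and shows that efficient paths with the same endpoints are at Hausdorff distance at most $h$.

\smallskip\textbf{Step 3.} We finish as in \cite{MM}. In a geodesic triangle with vertices $a,b,c$, let $c'$ be a vertex of $[a,b]$ nearest to $c$. The paths $[c,c']\cup[c',a]$ and $[c,c']\cup[c',b]$ are efficient, so they lie within $h$ of $[c,a]$ and $[c,b]$ respectively. This proves~(2), with center $c'$.
\end{proof}

\section{Surgery on splittings}
\label{SecSurgery}

We return to splittings of arbitrary rank. Fix a free splitting $b$ and one of its walls $\beta=\{B,B^*\}$.

\begin{lemma}[Surgery]\label{LemSurgery}
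Let $T$ be a splitting, let $A$ be minimal under inclusion among the half-spaces of $T$ that cross $\beta$, and let $H$ be the stabilizer of $A$. There is a splitting $T^\circ$ with the following properties:
\begin{enumerate}
\item Its edge group is a free factor of $H$, and is a proper one if $H\ne1$.
\item If $T'$ is compatible with $T$, and no half-space of $T'$ properly contained in $A$ crosses $\beta$, then $T'$ is compatible with $T^\circ$. In particular $T$ is compatible with $T^\circ$.
\item If $H=1$ then $i(T^\circ,b)<i(T,b)$.
\item Every element of $F$ that is elliptic in both $T$ and $b$ is elliptic in $T^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the tree of $b$, collapse every edge outside the $H$-orbit of $\beta$. This gives an $H$-tree with one orbit of edges and trivial edge stabilizers. To each of its vertices $v$, with stabilizer $H_v$, associate the \emph{region} $Z_v\subset\bdy F$. This is the closed set of points that lie on the same side as $v$ of every wall $g\beta$, $g\in H$. Distinct regions are disjoint.

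Since $B$ has a finite support, if elements $g_i\in F$ converge to $\xi\in\bdy F$ then one side of $g_i\beta$ shrinks to $\xi$. This has two consequences. First, a point lying in no region belongs to $\bdy H$, so the regions cover $\Omega$. Second, the complement of $Z_v$ consists of at most two $H_v$-orbits of pairwise disjoint clopen sets, and these accumulate only on $\bdy H_v$. So $Z_v-\bdy H_v$ is open.

\smallskip\textbf{Step 1: Choosing a region.} Let $v,v'$ be the endpoints of the edge $\beta$. If they are in one orbit then $H\cong H_v*\Z$, and every region meets $A$. Otherwise $H=H_v*H_{v'}$. If one factor is trivial, say $H_v$, then $Z_v$ is a side of $\beta$ and so meets $A$. If neither is trivial then $A$ meets one of the two regions, say $Z_v$. In all cases $H_v$ is a free factor of $H$, proper if $H\ne1$, and
$$A^\circ=A\cap Z_v$$
is a nonempty proper subset of $A$.

We have $Z_v\cap\bdy H\subset\bdy H_v$. For suppose that $g_i\in H$ converge to a point of the open set $Z_v-\bdy H_v$. As $Z_v$ has more than one point, $g_iZ_v$ meets $Z_v$ for large $i$, so $g_i\in H_v$, a contradiction. It follows that the characteristic function of $A^\circ$ extends to a locally constant function on $\bdy F-\bdy H_v$.

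\smallskip\textbf{Step 2: Nesting with other splittings.} Let $T'$ be as in~(2), and let $E\subsetneq A$ be a half-space of $T'$. Then $E$ crosses no wall $g\beta$ with $g\in H$, because $g^{-1}E\subsetneq A$. The set $E^*\supset A^*$ meets both sides of each of these walls. So $E$ lies in a single region, and is either contained in or disjoint from $A^\circ$. Every wall of $T'$ has a side of this form or a side containing $A$. Hence $A^\circ$ is nested with all half-spaces of $T'$.

\smallskip\textbf{Step 3: Nesting with translates.} If $g\in H$ then $gA^\circ$ equals $A^\circ$ or is disjoint from it, according as $g\in H_v$ or not. Let $g\notin H$. We show that $A^\circ$ and $gA^\circ$ are nested and distinct. This is clear if $gA\cap A=\emptyset$. If $gA\subsetneq A$ then $gA^\circ\subsetneq gA$, and $gA$ is contained in or disjoint from $A^\circ$ by Step~2. The case $A\subsetneq gA$ is symmetric.

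There remains the case $gA^*\subsetneq A$. By Step~2 there are regions $Z_1,Z_2$ with $gA^*\subset Z_1$ and $A^*\subset gZ_2$. We claim that $Z_1\cup gZ_2\supset\Omega$. A point outside this union would lie in a side $B_1$ of a wall in $H\beta$ with $B_1\cap gA^*=\emptyset$, and in a side $B_2$ of a wall in $gH\beta$ with $B_2\cap A^*=\emptyset$. But $A^*$ meets both sides of $B_1$, and $gA^*$ meets both sides of $B_2$. So $B_1$ would cross $B_2$, which is impossible for two half-spaces of $b$.

If $Z_1\ne Z_v$, the claim gives $A^\circ\subset gA\cap gZ_2$. Then $A^\circ$ is disjoint from $gA^\circ$ when $Z_2\ne Z_v$. When $Z_2=Z_v$ it is contained in $gA^\circ$, and properly so because $gA^\circ\supset A^*$. The case $Z_2\ne Z_v$ is symmetric. If $Z_1=Z_2=Z_v$ then $A^\circ\cup gA^\circ=\Omega$.

\smallskip\textbf{Step 4: Conclusion.} We have shown that $A^\circ$ is a half-space with stabilizer $H_v$ which is nested with its translates. Let $T^\circ$ be its splitting. Lemma~\ref{LemDictionary} and Step~2 give (1) and~(2). If $H=1$ then $A^\circ=A\cap B^\pm$, and (3) follows from (C1).

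For (4), suppose that $g$ is hyperbolic in $T^\circ$. After conjugating and inverting $g$, we have $\chi_{A^\circ}(g^+)=1$ and $\chi_{A^\circ}(g^-)=0$. Then $g^+\in Z_v-\bdy H_v$, so $g^\pm\notin\bdy H$. If $g$ is elliptic in $b$ then $g^-\in Z_v$. It follows that $\chi_A(g^+)\ne\chi_A(g^-)$, so $g$ is hyperbolic in $T$.
\end{proof}

\paragraph{Projection to free splittings.} Choose a total order on the set of all half-spaces which extends inclusion. If $T$ is compatible with $b$, put $\sigma T=b$. Otherwise let $A$ be the least of the finitely many half-spaces of $T$ crossing $\beta$, and put $\sigma T=T^\circ$.

By Lemma~\ref{LemSurgery}, the sequence $T,\sigma T,\sigma^2T,\ldots$ is a path which reaches $b$. It stays in every graph $\Sp(\A)$ that contains $T$, so \emph{every graph $\Sp(\A)$ is connected}. Let $\pi T$ be the first free splitting in the sequence. It is reached in at most $\rank(T)$ steps, and $\pi T=T$ if $T$ is free.

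\begin{lemma}\label{LemLadder}
Let $T,T'$ be compatible splittings of rank $\le k$. There are free splittings $\pi T=p_0,p_1,\ldots,p_N=\pi T'$, with $N\le k+1$, such that each pair $p_{i-1},p_i$ is compatible with a common splitting of the form $\sigma^jT$ or $\sigma^jT'$, where $j\le k$.
\end{lemma}

\begin{proof}
Given a compatible pair other than $(b,b)$, we can apply $\sigma$ to an entry different from $b$ so that the pair remains compatible. This is clear if both entries are compatible with $b$. Otherwise, take the least half-space crossing $\beta$ that belongs to either entry, apply $\sigma$ to that entry, and use Lemma~\ref{LemSurgery}(2).

Run this process starting from $(T,T')$. By symmetry we may assume that the first entry becomes free no later than the second. At that moment the pair is $(\pi T,\sigma^{j_0}T')$, and $\pi T'=\sigma^rT'$ with $j_0\le r\le k$. From then on the first entry is always free. For $1\le i\le r-j_0$, let $p_i$ be the first entry at the moment when the second passes from $\sigma^{j_0+i-1}T'$ to $\sigma^{j_0+i}T'$; it is compatible with both of these. Together with $p_0=\pi T$ and $p_{r-j_0+1}=\pi T'$, this is the required sequence.
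\end{proof}

\section{Proof of the Main Theorem: the upper bound}
\label{SecUpper}

\subsection{Hyperbolicity}

\begin{proof}[Proof of item (1)]
Let $\A$ have rank $\le k$, and let $d_\A$ be the metric of $\Sp(\A)$. On free splittings we have $d_\A\le d$.

\smallskip\textbf{Step 1.} \emph{Given a path of length $L\ge1$ from $T$ to $T'$ in $\Sp(\A)$, every $\Sp_0$-geodesic from $\pi T$ to $\pi T'$ lies within $d_\A$-distance}
\begin{equation}\label{EqLog}
k+1+h+h\,\bigl\lceil\log_2\bigl((k+1)L\bigr)\bigr\rceil
\end{equation}
\emph{of the path.} Indeed, Lemma~\ref{LemLadder} joins $\pi T$ to $\pi T'$ by a concatenation of at most $(k+1)L$ geodesics $[p,q]$ of $\Sp_0$. For each of them, $p$ and $q$ are compatible with a common vertex of $\Sp(\A)$ lying within $k$ of the path. By (U1) and Theorem~\ref{ThmZero}(1), the geodesic $[p,q]$ lies within $k+1+h$ of the path. By Theorem~\ref{ThmZero}(2) and repeated bisection, a geodesic of $\Sp_0$ lies within $h\lceil\log_2N\rceil$ of any concatenation of $N$ geodesics with the same endpoints. This proves the estimate.

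\smallskip\textbf{Step 2.} Let $Z$ be a geodesic of $\Sp(\A)$ from $T$ to $T'$, and let $\gamma$ be a geodesic of $\Sp_0$ from $\pi T$ to $\pi T'$. Choose $u\in\gamma$ at maximal $d_\A$-distance $R$ from $Z$. We bound $R$, assuming that $R\ge1$.

If some vertex of $\gamma$ before $u$ is at $d_\A$-distance exactly $2R$ from $u$, call it $x$. Otherwise put $x=T$; in this case $d_\A(x,u)\le2R+k$. Define $y$ in the same way on the other side of $u$. In all cases $u$ lies on the subsegment of $\gamma$ from $\pi x$ to $\pi y$.

Join $x$ and $y$ by geodesics to nearest points of $Z$, and join those points along $Z$. This path has length at most $8R+2k$ and stays at distance at least $R$ from $u$. By \eqref{EqLog},
$$R\le k+1+h+h\,\bigl\lceil\log_2\bigl((k+1)(8R+2k)\bigr)\bigr\rceil.$$
This first bounds $R$ by a universal multiple of $k+1$. Substituting that bound on the right gives $R\le k+\kappa'\log(k+2)$ with $\kappa'$ universal.

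\smallskip\textbf{Step 3.} Given a geodesic triangle in $\Sp(\A)$, join the $\pi$-images of its vertices by geodesics of $\Sp_0$. Some vertex is within $h$ of these three geodesics. By Step~2 it is within $k+\kappa'\log(k+2)+h$ of each side of the given triangle.
\end{proof}

\subsection{Projection to the free factor graph}

For $n\ge3$ the free factor graph $\FF$ has a vertex for each conjugacy class of nontrivial proper free factors, with edges given by inclusion. For $n=2$ we take the Farey graph on the same vertex set. We use one fact about it: fully irreducible outer automorphisms act on $\FF$ with positive translation length, and in particular $\FF$ is unbounded. This is classical for $n=2$, and is \cite[Theorem~9.3]{BF} for $n\ge3$.

For a free splitting $p$, let $\tau(p)\subset\FF$ be the set of factors that are elliptic in $p$. It is nonempty, and $\tau(p)\cup\tau(q)$ has bounded diameter when $p,q$ are compatible.

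\begin{proposition}\label{PropFF}
For each $k$ the map $\tau\circ\pi$ is coarsely Lipschitz from $\Sp_k$ to $\FF$. Consequently $\Sp(\A)$ has infinite diameter for every family of rank $\le k$, and fully irreducible outer automorphisms act loxodromically on $\Sp_k$.
\end{proposition}

\begin{proof}
By Lemma~\ref{LemLadder} it suffices to bound the diameter of $\tau(p)\cup\tau(q)$ when $p,q$ are compatible with a common splitting $Q$. If $Q$ is free then $d(p,q)\le2$. Otherwise the edge group of $Q$ is nontrivial and is elliptic in both $p$ and $q$, so the smallest free factor containing it lies in $\tau(p)\cap\tau(q)$. The consequences follow because $\pi$ is the identity on $\Sp_0$ and $\tau$ is equivariant.
\end{proof}

\begin{lemma}\label{LemGeneric}
Let $G<F$ be finitely generated and contain a primitive element $x$ of $F$. For each $k$ there is $y\in G$ such that $G$ is elliptic in every splitting of $F$ of rank $\le k$ in which both $x$ and $y$ are elliptic.
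\end{lemma}

\begin{proof}
The element $x$ is primitive in $G$, so we may assume that $\rank(G)\ge2$. Suppose that $x$ and a primitive element $y$ of $G$ are elliptic in a splitting of rank $\le k$, but that $G$ is not. Take the minimal subtree of $G$ and collapse all but one orbit of edges. We obtain a splitting $T$ of $G$ in which $x,y$ are elliptic. The intersection of subgroups of ranks $r,r'$ of a free group has rank at most $2rr'+1$ \cite{Neumann}, so $T$ has rank at most $K=2k\rank(G)+1$.

Apply Section~\ref{SecSurgery} to $G$, with a target in which $x$ is elliptic. By Lemma~\ref{LemSurgery}(4), there is a free splitting within distance $K$ of $T$ in $\Sp_K(G)$ in which $x$ is elliptic. The same holds for $y$. By Proposition~\ref{PropFF}, the distance from $\langle x\rangle$ to $\langle y\rangle$ in the free factor graph of $G$ is bounded in terms of $K$ and $\rank(G)$. That graph is unbounded and its rank one factors are $1$-dense, so we may choose $y$ to violate this bound.
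\end{proof}

\section{Proof of the Main Theorem: the lower bounds}
\label{SecLower}

Fix a basis $x_1,\ldots,x_{n-1},t$ of $F$. Put $x=x_1$, and let $\psi\colon F\to\Z$ be the exponent sum of $x$.

\subsection{Towers}

For finitely generated subgroups $P,M<F$ put
$$V(P,M)=\langle x_1,\ldots,x_{n-1},\,tPt^{-1},\,t^{-1}Mt\rangle,\qquad E(P,M)=\langle P,\,t^{-1}Mt\rangle.$$
Call $(P,M)$ \emph{admissible} if $P,M<V(P,M)$, and $F$ is the HNN extension of $V(P,M)$ with stable letter $t$ conjugating $E(P,M)$ to $tE(P,M)t^{-1}$. Let $T(P,M)$ be the corresponding splitting. The pair $(1,1)$ is admissible.

\begin{lemma}\label{LemFold}
Let $(P,M)$ be admissible, and let $P',M'$ be finitely generated subgroups of $V(P,M)$ containing $P,M$ respectively. Then $(P',M)$ and $(P,M')$ are admissible, and $T(P,M)$, $T(P',M)$, $T(P,M')$ are pairwise compatible.
\end{lemma}

\begin{proof}
Write $V=V(P,M)$, $E=E(P,M)$, $E'=E(P',M)$, $E''=E(P,M')$. Then $E'$ and $tE''t^{-1}$ lie in $V$, and $E$ lies in $E'$ and $E''$. Form a circle of groups with vertex groups $V,E',E''$ and with three edges: one from $V$ to $E'$ with group $E'$; one from $E'$ to $E''$ with group $E$; and one from $E''$ to $V$ with group $E''$, embedded in $V$ by conjugation by $t$. Collapsing all but the second edge gives $T(P,M)$, so this is a decomposition of $F$. Collapsing all but the first edge gives $T(P',M)$, and collapsing all but the third gives $T(P,M')$.
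\end{proof}

Fix $k\le\infty$ and an integer $m\ge2$. A \emph{positive $m$-tower} is a sequence of finitely generated subgroups $1=P_0<P_1<\cdots$ such that:
\begin{description}
\item[(T1)] $x^m\in P_1$, and $P_{i+1}<V(P_i,1)\cap\psi^{-1}(m\Z)$.
\item[(T2)] If $P_{i+1}$ is elliptic in a vertex of $\Sp_k$ then so is $V(P_i,1)$.
\end{description}
A \emph{negative $m$-tower} $(M_j)$ is defined in the same way, using $V(1,M_j)$.

Towers exist. If $k=\infty$, take $P_{i+1}=V(P_i,1)\cap\psi^{-1}(m\Z)$, which has finite index in $V(P_i,1)$. If $k<\infty$, take $P_{i+1}=\langle P_i,x^m,y^m\rangle$, where $y$ is given by Lemma~\ref{LemGeneric} for $G=V(P_i,1)$. In this case $\rank(P_i)\le i+1$. Negative towers are constructed likewise, and we always use these constructions.

Given a positive and a negative tower, Lemma~\ref{LemFold} shows that every $(P_i,M_j)$ is admissible, and that
\begin{equation}\label{EqTriangle}
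T(P_i,M_j),\quad T(P_{i+1},M_j),\quad T(P_i,M_{j+1})\quad\text{are pairwise compatible.}
\end{equation}
When $k<\infty$, the splitting $T(P_i,M_j)$ has rank at most $i+j+2$. Define
$$\rho_P(T)=\sup\{i : P_i\text{ is elliptic in }T\},$$
and define $\rho_M$ similarly. By (T1) we have $\rho_P(T(P_i,M_j))\ge i+1$ and $\rho_M(T(P_i,M_j))\ge j+1$.

\begin{lemma}\label{LemRho}
If $P_{i+1}$ is elliptic in $T\in\Sp_k$ then $P_i$ fixes an edge of $T$, and similarly for negative towers. The functions $\rho_P,\rho_M$ are finite and $1$-Lipschitz on $\Sp_k$.
\end{lemma}

\begin{proof}
By (T2) the group $V(P_i,1)$ fixes a vertex $o$. It contains $P_i$ and $tP_it^{-1}$, so $P_i$ fixes the segment $[o,t^{-1}o]$. This segment is nondegenerate, since $V(P_i,1)$ and $t$ generate $F$. The argument for $M_j$ is the same.

A subgroup fixing an edge of $T$ is elliptic in every splitting compatible with $T$, which gives the Lipschitz property. Both functions are at most $1$ at the free splitting $T(1,1)$, and $\Sp_k$ is connected, so they are finite.
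\end{proof}

\subsection{The graphs $\Sp_k$ and $\Sp_\infty$}

\begin{proof}[Proof of item (3)]
Take a positive $2$-tower and a negative $3$-tower, and write $T_{ij}=T(P_i,M_j)$. The edge group of $T_{0j}$ lies in $\psi^{-1}(3\Z)$, so $x^2$ fixes no edge, and $\rho_P(T_{0j})=1$ by Lemma~\ref{LemRho}. Similarly $\rho_M(T_{i0})=1$. By \eqref{EqTriangle} and the Lipschitz property,
$$\rho_P(T_{ij})=i+1,\qquad \rho_M(T_{ij})=j+1$$
whenever $i+j\le k-2$. For $k=\infty$ this shows that the distance from $T_{ij}$ to $T_{i'j'}$ lies between $\max\{|i-i'|,|j-j'|\}$ and $|i-i'|+|j-j'|$. This is the required quadrant.

For $k<\infty$ put $N=k-2$. The three paths $(T_{i0})$, $(T_{0j})$ and $(T_{i,N-i})$, each of length $N$, form a geodesic triangle in $\Sp_k$. If a vertex $W$ is within $\delta$ of all three sides then
$$\rho_P(W)\le1+\delta,\qquad\rho_M(W)\le1+\delta,\qquad\rho_P(W)+\rho_M(W)\ge N+2-2\delta.$$
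Hence $\delta\ge N/4$.
\end{proof}

\subsection{An extremal family}

Let $3\le k<\infty$, and let $\A$ be the family of subgroups $H$ of rank $\le k$ such that $\psi(H)\ne\Z$. The element $x$ fixes no edge of any splitting in $\Sp(\A)$, so it fixes at most one vertex. For a positive and a negative tower put
$$\rho_{PM}(T)=\max\{i+j : E(P_i,M_j)\text{ is elliptic in }T\}.$$
We have $\rho_{PM}\le\rho_P+\rho_M$. Also $\rho_{PM}(T(P_i,M_j))\ge i+j+1$, because $E(P_{i+1},M_j)<V(P_i,M_j)$.

\begin{lemma}\label{LemJoint}
The function $\rho_{PM}$ is $1$-Lipschitz on $\Sp(\A)$.
\end{lemma}

\begin{proof}
Suppose that $E(P_i,M_j)$ fixes a vertex $q$ of $T$, with $i+j\ge1$. It suffices to show that $E(P_{i-1},M_j)$ or $E(P_i,M_{j-1})$ fixes an edge. If $i=0$ or $j=0$ this is Lemma~\ref{LemRho}.

Otherwise $V(P_{i-1},1)$ and $V(1,M_{j-1})$ are elliptic by (T2). Both contain $x$, so they fix the same vertex $o$. The group they generate contains $E(P_i,M_{j-1})$ and $tE(P_{i-1},M_j)t^{-1}$. So the first of these fixes $[o,q]$ and the second fixes $[o,tq]$. The two segments are not both degenerate, for then $F$ would fix $o$.
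\end{proof}

\begin{proof}[Proof of item (2)]
Put $N=k-2$. Choose distinct primes $p_s$, $s\in\Z/6$, and put $m_s=p_sp_{s+1}$. For even $s$ choose a positive $m_s$-tower $P^s$, and for odd $s$ a negative $m_s$-tower $M^s$. Let $\rho_s$ be the function of the tower with index $s$. The numbers $m_s,m_{s'}$ have a common factor exactly when $s,s'$ are equal or adjacent. So for even $s$ and $i+j\le N$, the splitting $T(P^s_i,M^{s\pm1}_j)$ lies in $\Sp(\A)$.

For even $s$, define a path $Z_s$ of length $2N$ from $T(P^s_N,1)$ to $T(P^{s+2}_N,1)$. It runs through the splittings $T(P^s_{N-j},M^{s+1}_j)$ for $j=0,\ldots,N$, and then through the splittings $T(P^{s+2}_i,M^{s+1}_{N-i})$ for $i=0,\ldots,N$. This is a path by \eqref{EqTriangle}.

\smallskip\textbf{Step 1: The paths $Z_s$ are geodesics.} The function $\rho_s$ is at least $N+1$ at the initial point of $Z_s$, and $\rho_{s+2}$ is at least $N+1$ at its terminal point. A shorter path would therefore contain compatible splittings $T,T'$ with $\rho_s(T)\ge2$ and $\rho_{s+2}(T')\ge2$.

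Let $\widehat T$ be a minimal tree collapsing onto $T$ and $T'$, each of whose edges survives in one of them. Then $x$ fixes no edge of $\widehat T$. By Lemma~\ref{LemRho} the element $x^{m_s}$ fixes an edge of $T$, and hence one of $\widehat T$. So $x$ fixes a unique vertex $\hat o\in\widehat T$. Its image $o\in T$ is the unique vertex fixed by $x$, and so it is fixed by the elliptic group $V(P^s_1,1)$. As in Lemma~\ref{LemRho}, $x^{m_s}$ fixes the nondegenerate segment $[o,t^{-1}o]$. It therefore fixes an edge of $[\hat o,t^{-1}\hat o]$, and hence the first edge of that segment.

The same argument with $T'$ shows that $x^{m_{s+2}}$ fixes this first edge. The two exponents are coprime, so $x$ fixes it, a contradiction.

\smallskip\textbf{Step 2: The triangle $Z_0\cup Z_2\cup Z_4$ has no near center.} Let $W\in\Sp(\A)$ have edge group $H$. If $\rho_s(W)\ge2$ then $m_s\in\psi(H)$, by Lemma~\ref{LemRho}. Since $\psi(H)\ne\Z$, the set of such $s$ is contained in a pair of adjacent indices. So for some even $s$, all three of $\rho_s,\rho_{s+1},\rho_{s+2}$ are at most~$1$ at $W$.

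Each vertex of $Z_s$ has the form $T(P_i,M_j)$ with $i+j=N$, where $P$ is $P^s$ or $P^{s+2}$ and $M=M^{s+1}$. The function $\rho_{PM}$ is at least $N+1$ at this vertex and at most $2$ at $W$. By Lemma~\ref{LemJoint}, the distance from $W$ to $Z_s$ is at least $N-1=k-3$.
\end{proof}

\end{document}
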